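# The sharp crossing lemma for non-homotopic multigraphs, and the size of k-systems of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimum number of crossings in a non-homotopic multigraph with $n$ vertices and $m$ edges in the plane is
$$\Big(\frac1{2\pi^2}+o(1)\Big)\frac{m^2}{n-1}\ln^2\frac mn$$
as $m/n\to\infty$, uniformly in $n\ge2$. This settles a problem of Pach, Tardos and Tóth, with the exact constant. The same method shows that a family of pairwise non-homotopic arcs, or simple closed curves, any two of which cross at most $k$ times, has $O_k(|\chi|^{k+1})$ members on an orientable surface of Euler characteristic $\chi<0$. The arcs may cross themselves. For closed curves this proves the conjectured growth rate of $k$-systems for every $k$.

## 1. Introduction

The crossing lemma says that a drawing of a simple graph with $n$ vertices and $m>4n$ edges has $\Omega(m^3/n^2)$ crossings. For multigraphs some hypothesis on parallel edges is needed. Kaufmann, Pach, Tóth and Ueckerdt [KPTU] proved the tight bound $\Omega(m^{2.5}/n^{1.5})$ when any two parallel edges form a simple closed curve with a vertex on each side. Pach, Tardos and Tóth [PTT] then asked what happens under the weakest possible hypothesis.

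Let $G$ be a multigraph drawn in the plane or on a closed orientable surface. Loops and self-crossing edges are allowed, and no edge passes through a vertex. Two edges are *homotopic* if one can be deformed into the other with its ends fixed and its interior avoiding all vertices. The multigraph is *non-homotopic* if no two edges are homotopic and no loop is trivial. We write $\operatorname{cr}(G)$ for the number of crossings, including self-crossings, counted with multiplicity.

Let $S$ be the surface with the vertices removed, and put $c=-\chi(S)$. We assume $c\ge1$. In the plane, $c=n-1$.

### 1.1 The crossing lemma

Let $\operatorname{cr}(n,m)$ be the minimum of $\operatorname{cr}(G)$ over non-homotopic multigraphs in the plane with $n$ vertices and $m$ edges. For $n\ge2$ and $m>4n$, it was shown in [PTT] that
$$\frac{m^2}{24n}\le \operatorname{cr}(n,m)\le 30\,\frac{m^2}{n}\log_2^2\frac mn. \tag{1}$$
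Hubard and Parlier [HP] improved the constant in the upper bound. For $m\ge e^6(c+1)$ they also proved
$$\operatorname{cr}(G)\ge \frac{m^2}{512c}\Big(\ln^2\frac{m}{e^6(c+1)}-256c\Big).$$
This gives the order of growth for fixed $n$, but it is positive only when $m>e^{16\sqrt c}$.

**Theorem 1.**

(a) *Every non-homotopic multigraph with $m\ge4c$ edges satisfies*
$$\operatorname{cr}(G)\ \ge\ \frac{m^2}{2\pi^2c}\ln^2\frac m{4c}-\frac{m^2}{4c}.$$

(b) *As $m/n\to\infty$, uniformly in $n\ge2$,*
$$\operatorname{cr}(n,m)=\frac{m^2\ln^2(m/n)}{2\pi^2(n-1)}\left(1+O\Big(\frac{\ln\ln(m/n)}{\ln(m/n)}\Big)\right).$$

With (1), this gives $\operatorname{cr}(n,m)=\Theta\big(\frac{m^2}n\ln^2\frac mn\big)$ in the whole range $m>4n$.

### 1.2 The number of edges

The second problem of [PTT] asks for the largest number $f(n,k)$ of pairwise non-homotopic oriented loops in the plane minus $n$ points, subject to the following conditions. The loops are based at a common point and do not pass through it. Each has fewer than $k$ self-crossings, and any two cross fewer than $k$ times.

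The lower bounds in [PTT] are $2^{\sqrt{nk}/3}$ for $2\le n\le2k$ and $(n/k)^{k-1}$ for $n\ge2k$. The best upper bound is $e^{O(\sqrt{nk})}$ [HP], improving on [GISW]. This determines the order of $\ln f$ for $k\ge n\ge2$. For fixed $k$, the gap lies between a polynomial and $e^{O(\sqrt n)}$.

For arcs *without* self-crossings, Przytycki [Pr] proved that the maximum number pairwise crossing at most $k$ times is $\Theta_k(c^{k+1})$. As noted in [GISW], this answers the closing question of [KPTU].

Write $(2k+3)!!=1\cdot3\cdots(2k+3)$.

**Theorem 2.** *Suppose any two distinct edges of a non-homotopic multigraph with $m$ edges cross at most $k$ times.*

(a) *With no restriction on self-crossings, $m\le(2k+3)!!\,(6c)^{k+1}$.*

(b) *If each edge has at most $k$ self-crossings and $1\le k\le c$, then $m\le(30c/k)^{35k}$.*

*Moreover, $f(n,k)=\Theta_k(n^k)$ for every fixed $k$, and $\ln f(n,k)=\Theta\big(k\ln(2n/k)\big)$ uniformly for $1\le k\le n$.*

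### 1.3 Closed curves

A *$k$-system* is a set of pairwise non-homotopic, essential, non-peripheral simple closed curves, any two of which have geometric intersection number at most $k$. The problem of finding its maximum size goes back to Juvan, Malnič and Mohar [JMM], and to Farb and Leininger.

On the closed surface of genus $g$, the answer was conjectured to be $\Theta_k(g^{k+1})$; see Greene [G]. Improving on [Pr] and [ABG], Greene proved the upper bound $O_k(g^{k+1}\log g)$. There are $k$-systems of size $\Omega_k(g^{k+1})$ [G, Proposition 4]. Aougab and Gaster [AG] removed the logarithm for $k=1$, with the bound $2016|\chi|^2+338|\chi|$, and left $k\ge2$ open.

**Theorem 3.** *A $k$-system on a punctured orientable surface of Euler characteristic $-c<0$ has at most $(2k+3)!!\,(6c)^{k+1}$ curves. On the closed orientable surface of genus $g\ge1$, the same bound holds with $c=2g-1$. Hence, for every fixed $k$, the largest $k$-system on that surface has size $\Theta_k(g^{k+1})$.*

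### 1.4 Method and credit

We encode edges by their left and right turns in an ideal triangulation, so that crossings appear as inversions in a binary forest. This way of detecting crossings is classical [BS]. Parlier [Pa] recently used inversions to count closed geodesics with few self-intersections.

The main new tool is a sharp inequality between inversions and entropy (Lemma 6). The induction in Lemma 7 is a combinatorial version of Przytycki's argument, and Lemma 8 uses an induction of Sauer–Shelah type. Section 6 borrows the idea of special factors from combinatorics on words. Its terminal words play a role similar to the maximal tulips of [AG].

## 2. From crossings to forests

Give the punctured surface $S$ a complete hyperbolic metric of finite area, so $S=\mathbb H/\Pi$. Fix an ideal geodesic triangulation. It has $2c$ triangles and $3c$ sides. Lift it to $\mathbb H$, and put
$$N=6c.$$

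We use the following standard facts (see [FM]). A lift of a nontrivial edge joins two distinct cusp points of $\partial\mathbb H$. The $\Pi$-orbit of this pair determines the homotopy class of the edge. If the geodesics with the same ends as two lifts cross, then the lifts meet. Different orbits of such pairs of lifts give different crossings in the drawing. So, for lower bounds on crossings, we may replace all lifts by geodesics and count orbits of crossing pairs.

### 2.1 Gates

A *gate* is a side of the lifted triangulation together with a direction in which to cross it. The group $\Pi$ acts freely on gates, with $N$ orbits. The orbit of a gate is its *label*.

A gate $s$ leads into a triangle. The other two sides of that triangle, directed outwards, are its left and right *successors* $sL$ and $sR$. Similarly, $s$ has a left and a right *predecessor*. Since $\Pi$ acts freely on triangles, the two successors have different labels, and so do the two predecessors.

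The *past* $P(s)$ is the open arc of $\partial\mathbb H$ behind $s$. The *future* $F(s)$ is the arc in front of $s$, including its right endpoint but not its left one. Order both arcs from left to right, as seen when crossing $s$. Then
$$F(s)=F(sL)\sqcup F(sR),\qquad F(sL)<F(sR).$$
The pasts of the left and right predecessors are disjoint subarcs of $P(s)$, in that order.

An oriented geodesic $(x,y)$ *passes* $s$ if $x\in P(s)$ and $y\in F(s)$. It then passes exactly one of $sL$ and $sR$, and we say that it *turns* left or right at $s$. Two oriented geodesics *swap at $s$* if both pass $s$, their initial points differ, the one with the smaller initial point turns right, and the other turns left.

**Lemma 4.** *Two oriented geodesics that swap at a gate cross each other, and they swap at no other gate. Of the four ways to orient two geodesics, at most two produce a swap.*

*Proof.* If $(x,y)$ and $(x',y')$ swap at $s$ with $x<x'$, then $y'<y$. Their endpoints alternate on the circle, so they cross.

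Suppose a geodesic passes two distinct gates $s$ and $s'$. The two sides do not cross, their pasts meet, and their futures meet. So one gate lies ahead of the other. If $s'$ lies ahead of $s$, then $F(s')$ is contained in $F(sL)$ or in $F(sR)$. Two geodesics that pass both gates therefore turn the same way at $s$. This proves uniqueness.

Finally, suppose $(x,y)$ swaps with $(x',y')$ at $s$ and with $(y',x')$ at $s'$. Then $F(s)$ and $F(s')$ are nested. But $y'\in F(s)\setminus F(s')$ and $x'\in F(s')\setminus F(s)$, a contradiction. ∎

### 2.2 Ordered forests

An *ordered forest* is a finite rooted forest with the following structure.

- Each node has at most one left child and at most one right child.
- Each node has a label.
- The nodes with any one label are linearly ordered. This order need not be related to the forest structure.

A node with two children is a *fork*. An *antichain* is a set of nodes none of which is an ancestor of another. The subforest *spanned* by a set of nodes consists of those nodes and their ancestors.

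Let $\alpha,\beta$ be nodes, possibly equal. An *inversion of $(\alpha,\beta)$* is an ordered pair $(h,h')$ of nodes with the same label, where $h$ is a proper ancestor of $\alpha$ and $h'$ is a proper ancestor of $\beta$, such that either

- $h<h'$, the path to $\alpha$ turns right at $h$, and the path to $\beta$ turns left at $h'$; or
- $h>h'$, the path to $\alpha$ turns left at $h$, and the path to $\beta$ turns right at $h'$.

Let $I(\alpha,\beta)$ be the number of inversions of $(\alpha,\beta)$.

**Lemma 5.** *The $2m$ oriented edges of a non-homotopic multigraph $G$ are the leaves of an ordered forest with at most $N$ roots and at most $N$ labels, in which*
$$\sum_{\alpha,\beta}I(\alpha,\beta)\le4\operatorname{cr}(G).$$
*The sum is over ordered pairs of leaves. If $\alpha,\beta$ come from distinct edges, then $I(\alpha,\beta)$ is at most the number of crossings between these edges. Also, $I(\alpha,\alpha)$ is at most twice the number of self-crossings of $\alpha$.*

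*Proof.* Fix a cusp point $x$. Under the successor relation, the gates $s$ with $x\in P(s)$ form disjoint infinite binary trees. Their roots are the sides opposite $x$ in the triangles at $x$. The stabilizer of $x$ permutes these trees freely. A geodesic $(x,y)$ passes exactly the gates of one infinite branch. This branch determines $y$, because the futures along it shrink to a point.

Hence the $\Pi$-orbits of pairs $(x,s)$, with $x$ a cusp point in $P(s)$, form a forest of infinite binary trees. It has one root for each of the $N$ corners of triangles in $S$. Give the orbit of $(x,s)$ the label of $s$. To compare two nodes with the same label, represent them as $(x,s)$ and $(x',s)$, and compare $x$ with $x'$ in $P(s)$.

No element of $\Pi$ exchanges the ends of a geodesic. So the $2m$ oriented edges give $2m$ distinct branches. Keep only these branches, and cut them off at a depth where all have separated.

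An inversion of $(\alpha,\beta)$ gives an orbit of triples consisting of a lift of $\alpha$, a lift of $\beta$, and a gate at which they swap. The triple determines the inversion. By Lemma 4, the two lifts cross and determine the gate. This proves the last two assertions.

For the sum, an unordered pair of crossing lifts can be ordered in two ways. By Lemma 4, at most two of its orientations produce a swap. ∎

## 3. The entropy inequality

**Lemma 6.** *Suppose an ordered forest has $M$ leaves and at most $t$ roots, and its forks use at most $r\ge1$ labels. For every positive integer $j$ with $t+j\le M$,*
$$\sum_{\alpha,\beta}I(\alpha,\beta)\ \ge\ \frac{3M^2}{\pi^2r}\ln^2\frac M{t+j}-\frac{M^2}{2j},$$
*where the sum is over ordered pairs of leaves.*

*Proof.* List the leaves of each tree from left to right. Cut these lists into at most $t+j$ *blocks* of consecutive leaves, each of size at most $\lceil M/j\rceil$. (This step plays the role of vertex splitting in [KPTU].)

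Call a fork $h$ *active* if some block has leaves below both of its children. Blocks are intervals, so this block is unique. Let $a_h$ and $b_h$ be its numbers of leaves below the left and right child. Put
$$m_h=a_h+b_h,\qquad q_h=b_h/m_h,\qquad \eta(q)=-q\ln q-(1-q)\ln(1-q).$$
Then $m_h\eta(q_h)=m_h\ln m_h-a_h\ln a_h-b_h\ln b_h$. Over the active forks of one block $B$, these terms telescope to $|B|\ln|B|$. By convexity,
$$E:=\sum_{h\text{ active}}m_h\eta(q_h)=\sum_B|B|\ln|B|\ \ge\ M\ln\frac M{t+j}. \tag{2}$$
Any two leaves of a block separate at exactly one fork, so
$$D:=\sum_{h\text{ active}}a_hb_h=\sum_B\binom{|B|}2\le\frac{M^2}{2j}. \tag{3}$$

In $L^2(0,1)$, consider the functions
$$\phi_q(u)=\mathbf 1_{u\le q}-q,\qquad \psi(u)=\eta'(u)=\ln\frac{1-u}u.$$
They satisfy
$$\langle\phi_q,\phi_{q'}\rangle=\min(q,q')-qq'\le q(1-q'),\qquad \langle\phi_q,\psi\rangle=\eta(q),\qquad \|\psi\|^2=\frac{\pi^2}3.$$
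The last identity follows from $\int_0^1\ln^2u\,du=2$ and $\int_0^1\ln u\,\ln(1-u)\,du=2-\pi^2/6$.

For a label $v$, let $A_v$ be the set of active forks with that label. Put
$$\Phi_v=\sum_{h\in A_v}m_h\phi_{q_h}.$$
Expanding the square gives
$$\|\Phi_v\|^2\le\sum_{h\in A_v}a_hb_h+2\sum_{\substack{h,h'\in A_v\\ h<h'}}b_ha_{h'}.$$
If $h<h'$, then $(h,h')$ is an inversion of at least $b_ha_{h'}$ ordered pairs of leaves, and so is $(h',h)$. Summing over $v$ and applying Cauchy–Schwarz twice, we get
$$D+\sum_{\alpha,\beta}I(\alpha,\beta)\ \ge\ \sum_v\|\Phi_v\|^2\ \ge\ \frac3{\pi^2}\sum_v\langle\Phi_v,\psi\rangle^2\ \ge\ \frac{3E^2}{\pi^2r}.$$
Now use (2) and (3). ∎

**Proof of Theorem 1(a).** Apply Lemma 6 to the forest of Lemma 5, with $M=2m$, $r=t=6c$ and $j=2c$. It gives
$$4\operatorname{cr}(G)\ge\frac{2m^2}{\pi^2c}\ln^2\frac m{4c}-\frac{m^2}c.\qquad∎$$

## 4. A matching construction

The lower bound in Theorem 1(b) follows from part (a). For the upper bound we use random geodesics, whose crossing statistics were studied by Lalley [L]. As in [PTT] and [HP], we work on a small surface and then take disjoint copies.

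Let $Y$ be the hyperbolic thrice-punctured sphere, which has area $2\pi$. Fix $o\in Y$ and a distance-minimizing ray $\rho$ from $o$ into a cusp $A$. The group $\pi_1(Y,o)$ is free of rank two. We take one generator to be the loop $p$ that follows $\rho$, circles $A$, and returns.

Let $\ell$ be a large integer and put $r=2\ln\ell$. Let $B$ be the ball of radius $r$ about $o$. By the geometry of cusps, the points at distance more than $r-1$ from $o$ have total area $O(e^{-r})$, and the injectivity radius on $B$ is $\Omega(e^{-r})$.

**Random arcs.** Let $\sigma$ be the geodesic segment of length $\ell$ whose initial unit tangent vector is uniformly random. The geodesic flow preserves the uniform measure. By considering the $\ell+1$ points at integer times, we get
$$\Pr(\sigma\not\subset B)=O(\ell e^{-r})=O(1/\ell).$$
The unit tangent bundle has volume $4\pi^2$. The flux of the flow through a fixed path of length $b$ is $b\int_0^{2\pi}|\sin\theta|\,d\theta=4b$. This gives Crofton's formula:
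$$\mathbb E\,\#\{\text{crossings of $\sigma$ with the path}\}=\frac{\ell b}{\pi^2}. \tag{4}$$

From now on condition on $\sigma\subset B$. Join the ends of $\sigma$ to $o$ by shortest paths, obtaining a loop with class $w(\sigma)\in\pi_1(Y,o)$. Extend both ends along $\rho$, obtaining an arc $a(\sigma)$ from $A$ to $A$. It consists of $\sigma$ and two *tails*. The parts of the tails in $B$ have total length at most $4r$.

**Crossings.** Take finitely many independent arcs of this kind. Almost surely their tails lie in a star of minimizing geodesics from $o$. Draw the tails as parallel strands along the star, joined by chords in a tiny disc about $o$. Then any two tails cross at most once.

By (4), the expected number of crossings between two independent arcs is at most
$$\big(1+O(1/\ell)\big)\frac{\ell^2+8r\ell}{\pi^2}+4=\frac{\ell^2}{\pi^2}+O(\ell\ln\ell). \tag{5}$$

The part of $a(\sigma)$ in $B$ can be cut into $\ell^{O(1)}$ geodesic pieces, each shorter than half the minimum injectivity radius on $B$. Any two such pieces cross at most once. So $a(\sigma)$ has $\ell^{O(1)}$ self-crossings. The same argument bounds the crossings of the loop with two fixed geodesic arcs dual to the free generators. Hence $w(\sigma)$ has word length $\ell^{O(1)}$.

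**Homotopy classes.** Fix $w\in\pi_1(Y,o)$ and the starting point of $\sigma$. If $\sigma\subset B$ and $w(\sigma)=w$, then a lift of $\sigma$ with a prescribed starting point must end in a prescribed ball of radius $r$ in $\mathbb H$.

Two segments of length $\ell$ that leave a point at angle $\theta$ end at distance $d$, where $\sinh(d/2)=\sinh\ell\,\sin(\theta/2)$. So the possible directions have measure $O(e^{r-\ell})$. Therefore
$$\Pr\big(w(\sigma)=w\big)=O(e^{r-\ell}).$$

Two loops $w,w'$ give homotopic arcs exactly when $w'\in\langle p\rangle w^{\pm1}\langle p\rangle$. The arc is trivial exactly when $w\in\langle p\rangle$. Each of these sets contains $O(b^2)$ reduced words of length at most $b$. So there is an absolute constant $C$ such that $a(\sigma)$ lies in any given homotopy class, including the trivial one, with probability at most $\ell^Ce^{-\ell}$.

**Choosing the edges.** Let $\mu=\lceil m/(n-1)\rceil$. Choose $\ell=\ln\mu+O(\ln\ln\mu)$ so that $\mu\,\ell^Ce^{-\ell}\le1/\ell$.

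Draw $\mu$ random arcs one after another. Condition each on being nontrivial and not homotopic to an earlier one. Each conditioning event has probability at least $1-1/\ell$. So the joint law of any two of the arcs is at most $(1-1/\ell)^{-2}$ times the law of an independent pair. By (5), some outcome has at most
$$\frac{\mu^2}2\Big(\frac{\ell^2}{\pi^2}+O(\ell\ln\ell)\Big)+\mu\,\ell^{O(1)}=\frac{\mu^2}{2\pi^2}\big(\ln^2\mu+O(\ln\mu\,\ln\ln\mu)\big) \tag{6}$$
crossings.

Now put vertices at $v_i=(i,0)$ for $0\le i\le n-1$. The circles about the origin of radii $i+\frac12$, for $1\le i\le n-2$, cut $S$ into $n-1$ pieces homeomorphic to $Y$. Copy the $\mu$ arcs into the $i$-th piece, sending $A$ to $v_i$.

The resulting loops are nontrivial and pairwise non-homotopic in $S$. To see this, give $S$ a hyperbolic metric in which the circles are geodesics. Each piece has geodesic boundary, so its distinct nontrivial classes of arcs are represented by distinct geodesics inside it. Distinct geodesic arcs are not homotopic in $S$.

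Delete surplus edges. The number of crossings is at most $n-1$ times (6). This proves Theorem 1(b). ∎

## 5. Edges that cross at most k times

For $k\ge-1$ put $T_k=(2k+3)!!\,N^{k+1}$. Then $T_{-1}=1$, and for $k\ge0$,
$$N+(2k+2)NT_{k-1}\le T_k. \tag{7}$$

**Lemma 7.** *Suppose an ordered forest has at most $N$ roots and at most $N$ labels, and $I(\alpha,\beta)\le k$ for all distinct leaves $\alpha,\beta$. Then it has at most $T_k$ leaves.*

*Proof.* We use induction on $k$. If $k=-1$, there cannot be two leaves. Let $k\ge0$, and fix a label $v$.

The path to a leaf $\alpha$ contains at most $2k+2$ forks with label $v$. Indeed, let $h_1<\dots<h_j$ be those at which it turns left. Choose a leaf $\beta$ below the right child of $h_1$. Then $\beta\ne\alpha$, and $(h_i,h_1)$ is an inversion of $(\alpha,\beta)$ for each $i\ge2$. So $j\le k+1$. Right turns are symmetric.

The forks with label $v$ therefore split into at most $2k+2$ antichains, according to how many such forks lie above them. Let $h<h'$ belong to one antichain. Choose a leaf $\alpha$ below the right child of $h$, and a leaf $\beta$ below the left child of $h'$. These leaves are distinct, and
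$$I(h,h')+1\le I(\alpha,\beta)\le k.$$
Apply the induction hypothesis to the subforest spanned by the antichain. It shows that the antichain has at most $T_{k-1}$ members.

The number of leaves equals the number of roots plus the number of forks. Now use (7). ∎

**Lemma 8.** *Let $1\le k\le N$. Suppose an ordered tree has at most $N$ labels, and $I(\alpha,\beta)\le2k$ for all leaves $\alpha,\beta$, equal or not. Then it has at most $e^{49k}(N/k)^{34k}$ leaves.*

*Proof.* For a set $A$ of labels, let $Z(A)$ be the largest size of a set of leaves that spans a subtree whose forks all have labels in $A$. If $Z(A)\ge2$, apply Lemma 6 to that subtree with $t=j=1$. It gives $\ln^2(Z(A)/2)\le\frac{\pi^2}3|A|(2k+\frac12)$. So in all cases
$$\ln Z(A)\le4\sqrt{k|A|}. \tag{8}$$

We claim that there is a downward closed set $\mathcal D\subset\mathbb Z_{\ge0}^N$, with as many elements as the tree has leaves, such that
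$$\prod_v(d_v+1)\le Z(\operatorname{supp}d)\qquad\text{for all }d\in\mathcal D. \tag{9}$$

We prove the claim for all labelled binary trees by induction. For a tree with one leaf, take $\mathcal D=\{0\}$. Otherwise, let the topmost fork have label $v$. Let $\mathcal D_L,Z_L$ and $\mathcal D_R,Z_R$ belong to its two subtrees. On each lattice line parallel to the $v$-axis, $\mathcal D_L$ and $\mathcal D_R$ occupy initial segments, say of sizes $i$ and $j$. Let $\mathcal D$ occupy the initial segment of size $i+j$. This set is downward closed and has the required size.

Let $d\in\mathcal D$. If $d_v=0$, then $d\in\mathcal D_L\cup\mathcal D_R$, and (9) follows by induction. If $d_v>0$, then $A=\operatorname{supp}d$ contains $v$. Apply the induction hypothesis to the last points of the two segments on the line through $d$. Since $Z_L$ and $Z_R$ are monotone,
$$Z(A)=Z_L(A)+Z_R(A)\ge(i+j)\prod_{u\ne v}(d_u+1)\ge\prod_u(d_u+1).$$
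This proves the claim.

If $d\in\mathcal D$ has support of size $r$, then (8) and (9) give $r\ln2\le4\sqrt{kr}$. So $r\le34k$, and $\prod_v(d_v+1)\le e^{24k}$. The number of such vectors with a given support of size $r$ is at most
$$e^{48k}\Big(\sum_{i\ge2}i^{-2}\Big)^r\le e^{48k}.$$
The number of possible supports is at most
$$\sum_{r\le34k}\binom Nr\le(N/k)^{34k}(1+k/N)^N\le e^k(N/k)^{34k}.\qquad∎$$

**Proof of Theorem 2.** In the forest of Lemma 5, keep one orientation of each edge. Lemma 7 gives (a). Applying Lemma 8 to each tree gives
$$m\le Ne^{49k}(N/k)^{34k}\le(5N/k)^{35k},$$
which is (b).

To bound $f(n,k)$ from above, regard the base point and the $n$ removed points as vertices, so that $c=n$. At most one loop becomes a trivial edge. Each class of unoriented edges arises from at most two loops. So $f(n,k)\le2m+1$, where $m$ satisfies (b), and also satisfies (a) with $k-1$ in place of $k$.

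For the lower bound we use a familiar construction (compare [Pr]). Put $\lfloor n/k\rfloor$ of the points on each of $k$ vertical lines, and the remaining points far away. Take a point $u$ to the left of all the lines and a point $u'$ to the right. For each choice of one gap on every line, draw a polygonal path from $u$ to $u'$ with its corners in those gaps. Use different corners for different paths.

Two paths cross at most $k-1$ times. Winding numbers show that they are pairwise non-homotopic. Now contract an arc from $u$ to $u'$ that avoids the paths and the points. This gives
$$f(n,k)\ge(\lfloor n/k\rfloor+1)^k,$$
which proves both lower bounds. ∎

## 6. Closed curves: proof of Theorem 3

If the surface is closed, put the curves in minimal position and remove a point that lies on none of them. So we may assume that $S$ is punctured.

Let $\Gamma$ be a $k$-system. Realize its curves by simple closed geodesics, and orient each arbitrarily. Closed curves have no starting point, so Lemma 5 does not apply. We build a forest from the places where curves merge.

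### 6.1 Words

A *word* is the sequence of labels along a nonempty finite sequence of successive gates. Its length $|w|$ is its number of letters. A word, together with the gate at any one of its positions, determines the whole sequence of gates.

Write $wL$ and $wR$ for the extensions of $w$ by the left and right successor of its last gate. Write $Lw$ and $Rw$ for its extensions by the left and right predecessor of its first gate.

A curve $\gamma\in\Gamma$ reads a periodic bi-infinite sequence of labels, which determines $\gamma$. Its least period $|\gamma|$ corresponds to one traversal of the curve. A word *occurs in $\gamma$* if it is a consecutive part of this sequence.

Two words $u,u'$ *cross at positions $(i,i')$* if some word $z$ has occurrences ending at position $i$ of $u$ and at position $i'$ of $u'$, one of which extends within its word to $LzR$ and the other to $RzL$.

**Lemma 9.** *Let $u,u'$ occur in $\gamma,\gamma'\in\Gamma$. If $\gamma=\gamma'$, they do not cross. If $|u|\le|\gamma|+2$ and $|u'|\le|\gamma'|+2$, they cross at no more than $k$ pairs of positions.*

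*Proof.* A crossing of the words gives lifts of $\gamma$ and $\gamma'$ that swap at the last gate of $z$. By Lemma 4 these lifts cross. This is impossible if $\gamma=\gamma'$, because $\gamma$ is simple.

A crossing never uses the first or last position of either word. Under the length bounds, distinct crossings therefore give distinct pairs of positions modulo the periods. So they give distinct orbits of triples (lift, lift, gate). By Lemma 4, they give distinct orbits of crossing pairs of lifts. There are at most $k$ such orbits. ∎

Call a word $w$ *special* if each of $Lw$ and $Rw$ occurs in some curve of $\Gamma$ whose period is at least $|w|-1$. There are finitely many special words, and their nonempty prefixes are special. So, under the prefix relation, they form a binary forest with at most one tree for each first letter.

**Lemma 10.** *An antichain of special words has at most $NT_{k-1}$ members.*

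*Proof.* It suffices to show that each tree has at most $T_{k-1}$ leaves.

Label each word by its last letter. To order words with the same label, read each one backwards. Record $L$ or $R$ for each step to a left or right predecessor, and finish with a symbol $*$. Compare these records lexicographically, with $L<*<R$.

Let $w,w'$ be distinct leaves of one tree, and let $y$ be their longest common prefix. We may assume that $w$ begins with $yL$ and $w'$ begins with $yR$. Then $Rw$ and $Lw'$ cross at the ends of these two copies of $y$.

We claim that every inversion $(h,h')$ of $(w,w')$ gives a further crossing of $Rw$ and $Lw'$, at the ends of the prefixes $h$ and $h'$.

If neither of $h,h'$ is a suffix of the other, this follows from the definitions, with $z$ their longest common suffix. Suppose next that $h$ is a proper suffix of $h'$. There are two cases.

- *$h'$ ends with $Lh$.* Then $h'<h$. So $w'$ turns right after $h'$, and $w$ turns left after $h$. Thus $w'$ contains $LhR$, while $Rw$ begins with $RhL$. This is the claimed crossing.

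- *$h'$ ends with $Rh$.* Then $h<h'$. So $w$ begins with $hR$, and $w'$ contains $RhL$. The prefixes $h$ and $y$ of $w$ are distinct, since $w$ turns differently after them. Let $z$ be the shorter one. Whichever it is, $hL$ begins with $zL$ and $w'$ begins with $zR$. So $Lw'$ contains both $RzL$ and $LzR$. This contradicts the first part of Lemma 9, so this case cannot occur.

The case where $h'$ is a proper suffix of $h$ is symmetric: exchange $w$ with $w'$ and $L$ with $R$. This proves the claim.

Since $w$ and $w'$ are special, Lemma 9 gives $I(w,w')+1\le k$. Now apply Lemma 7. ∎

Call $\gamma\in\Gamma$ *wrapped* if some word of length $|\gamma|+1$ occurs both in $\gamma$ and in another curve $\delta\in\Gamma$ with $|\delta|\ge|\gamma|$. We count wrapped and unwrapped curves separately.

### 6.2 Unwrapped curves

**Lemma 11.** *The set $\Gamma_0$ of unwrapped curves has at most $N+NT_{k-1}$ members.*

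*Proof.* Let $C(w)$ be the set of curves of $\Gamma_0$ in which $w$ occurs. Call $w$ *two-sided* if $C(Lw)$ and $C(Rw)$ are both nonempty.

Every two-sided word is special. Indeed, take $\gamma\in C(Lw)$ and $\delta\in C(Rw)$. If $\gamma\ne\delta$, then $|w|\le\min(|\gamma|,|\delta|)$, since neither curve is wrapped. If $\gamma=\delta$, then $|w|<|\gamma|$, since otherwise periodicity would determine the letter before $w$.

Call a two-sided word $w$ *terminal* if neither $wL$ nor $wR$ is two-sided. Prefixes of two-sided words are two-sided, so the terminal words form an antichain. By Lemma 10 there are at most $NT_{k-1}$ of them.

Let $H_t$ be the graph on $\Gamma_0$ in which two curves are adjacent if they share a word of length $t$. Then $H_{t+1}\subseteq H_t$. The graph $H_1$ has at most $N$ components, and $H_t$ has no edges when $t$ is large.

Let $|w|=t$. Then $C(w)=C(Lw)\cup C(Rw)$ is a union of two cliques of $H_{t+1}$. If $w$ is not two-sided, one of these cliques is empty. If $wL$ is two-sided, the clique $C(wL)$ meets both of them, and the same holds for $wR$. So $C(w)$ lies in one component of $H_{t+1}$ unless $w$ is terminal. If $w$ is terminal, $C(w)$ meets at most two components.

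Thus, by adding at most one edge to $H_{t+1}$ for each terminal word of length $t$, we recover the components of $H_t$. Summing over $t$ shows that $|\Gamma_0|$ is at most $N$ plus the number of terminal words. ∎

### 6.3 Wrapped curves

**Lemma 12.** *There are at most $(2k+1)NT_{k-1}$ wrapped curves.*

*Proof.* Let $\gamma$ be wrapped, with $\delta$ as in the definition. Extend the two occurrences of their common word backwards for as long as they agree. This stops, because two periodic sequences that agree on a half-line are equal.

The first $|\gamma|+1$ letters of the extended common word form a special word $w_\gamma$. It consists of one period of $\gamma$ followed by its first letter again, so it determines $\gamma$.

We will show that $w_\gamma$ has at most $2k$ proper prefixes of the form $w_\beta$. The words $w_\gamma$ then split into $2k+1$ antichains, and Lemma 10 finishes the proof.

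Let $\lambda=(x,y)$ be a lift of $\gamma$ that reads $w_\gamma$ starting at a gate $s$. For each proper prefix $w_\beta$, consider the lift of $\beta$ that reads $w_\beta$ starting at $s$. Let $\tau_\beta\in\Pi$ translate that lift forwards by one period.

The geodesic $\lambda$ passes $\tau_\beta s$. Hence $\tau_\beta^{-1}\lambda$ is a lift of $\gamma$ that passes $s$. These lifts differ from each other and from $\lambda$, since the numbers $|\beta|$ are distinct and nonzero modulo $|\gamma|$. Distinct lifts of $\gamma$ are disjoint and have no common endpoint. So those that pass $s$ are ordered from left to right, in the same way in $P(s)$ and in $F(s)$.

Suppose that $j\ge1$ of the lifts $\tau_\beta^{-1}\lambda$ lie to the right of $\lambda$. Choose the $\beta$ that gives the rightmost one. Write $\tau=\tau_\beta$, and let $(x_\beta,y_\beta)$ be its axis. We have
$$x<\tau^{-1}x\ \text{ in }P(s),\qquad y<\tau^{-1}y\ \text{ in }F(s).$$

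The map $\tau^{-1}$ sends $P(s)$ into itself and preserves the order. So the points $\tau^{-i}x$ increase to $x_\beta$. Likewise, $\tau$ sends $F(s)$ into itself and preserves the order. So $\tau y<y$, and the points $\tau^iy$ decrease to $y_\beta$. Thus $x<x_\beta$ and $y_\beta<y$, which means that the axis crosses $\lambda$.

By invariance, the axis also crosses $\tau^{-1}\lambda$, exactly one period away. Between these two crossings it meets the other $j-1$ lifts, because each of them separates $\lambda$ from $\tau^{-1}\lambda$. So $\beta$ crosses $\gamma$ at least $j$ times in one period, and $j\le k$.

By symmetry, at most $k$ of the lifts $\tau_\beta^{-1}\lambda$ lie to the left of $\lambda$. ∎

Lemmas 11 and 12, together with (7), give
$$|\Gamma|\le N+(2k+2)NT_{k-1}\le(2k+3)!!\,(6c)^{k+1}.$$
The matching lower bound $\Omega_k(g^{k+1})$ on closed surfaces is [G, Proposition 4]. This proves Theorem 3. ∎

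## References

- [ABG] T. Aougab, I. Biringer, J. Gaster, *Packing curves on surfaces with few intersections*, arXiv:1610.06514.
- [AG] T. Aougab, J. Gaster, *From arcs to curves: quadratic growth of 1-systems*, arXiv:2508.05555.
- [BS] J. Birman, C. Series, *An algorithm for simple curves on surfaces*, J. London Math. Soc. 29 (1984).
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- [G] J. E. Greene, *On curves intersecting at most once, II*, arXiv:1811.01413.
- [GISW] A. Girão, F. Illingworth, A. Scott, D. R. Wood, *Non-homotopic drawings of multigraphs*, arXiv:2401.10615.
- [HP] A. Hubard, H. Parlier, *Crossing number inequalities for curves on surfaces*, arXiv:2504.00916.
- [JMM] M. Juvan, A. Malnič, B. Mohar, *Systems of curves on surfaces*, J. Combin. Theory Ser. B 68 (1996).
- [KPTU] M. Kaufmann, J. Pach, G. Tóth, T. Ueckerdt, *The number of crossings in multigraphs with no empty lens*, arXiv:1808.10480.
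- [L] S. Lalley, *Self-intersections of closed geodesics on a negatively curved surface: statistical regularities*, in Convergence in Ergodic Theory and Probability, de Gruyter, 1996.
- [Pa] H. Parlier, *Counting curves with bounded intersection*, arXiv:2610.32723.
- [Pr] P. Przytycki, *Arcs intersecting at most once*, Geom. Funct. Anal. 25 (2015), 658–670.
- [PTT] J. Pach, G. Tardos, G. Tóth, *Crossings between non-homotopic edges*, arXiv:2006.14908.
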